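\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uK}{\underline K}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\centerline{\Large\bf Classification of Reduced Free Products}
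\vspace{0.3cm}
\centerline{\Large\bf of Nuclear C$^*$-algebras}
\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract:} We prove that tracial reduced free products of nuclear C$^*$-algebras with the UCT are classified, under Avitzour's condition, by their $K$-theory and trace. As applications, we show that the free group $\mathbb F_2$ is not determined by its reduced C$^*$-algebra, we decide when two free products of finite groups have isomorphic reduced C$^*$-algebras, and we show that topological free entropy dimension is unbounded on the generating families of the latter algebras.

\vspace{0.2cm}
\noindent{\bf Keywords:} Reduced free product, classification, Elliott invariant, topological free entropy dimension

\vspace{0.2cm}
\noindent{\bf 2020 Mathematics Subject Classification:} Primary 46L35, 46L09, Secondary 46L54, 46L80

\section{Introduction}

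Free entropy dimension was designed to count the free generators of an operator algebra. Voiculescu introduced its C$^*$-algebraic version $\delta_{top}$ in \cite{Voi}, and asked whether it depends only on the generated C$^*$-algebra. Hadwin and Shen \cite{HS} proved that it equals $1-1/\dim\A$ on the generators of a finite dimensional algebra $\A$, and its additivity in full free products was studied in \cite{HLS}. Behind these computations lies the question of when two free products are isomorphic. For reduced free products, $K$-theory gives a necessary condition \cite{PV,Ger}. One would like to know what else these algebras remember about their factors.

OpenAI \cite{OAI} recently proved that the free group factors are isomorphic. Shlyakhtenko \cite{Shl} then showed that semicircular C$^*$-algebras with different numbers of generators are isomorphic, as are reduced free powers of the Jiang--Su algebra $\mathcal Z$. He also found free absorption properties of $C_r^*(\mathbb F_n)$. In particular $\delta_{top}$ is not an invariant. Certain infinite reduced free products had earlier been shown to absorb $C[0,1]$ and $\mathcal Z$ by Hirshberg and Phillips \cite{HP}.

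In this paper we determine the complete invariant. For a unital C$^*$-algebra $\A$ with a trace $\tau$, put
$$
\Ell(\A)=\big(K_0(\A),\ [1],\ \tau_*\colon K_0(\A)\to\mathbb R,\ K_1(\A)\big).
$$
Avitzour's condition (Definition 2.1) is the usual hypothesis under which a reduced free product is simple.

\vspace{0.2cm}
\noindent{\bf Theorem 5.2:} {\em Let $\A$ and $\B$ be reduced free products, with respect to faithful tracial states, of finitely or countably many separable unital nuclear C$^*$-algebras satisfying the UCT. Assume that both satisfy Avitzour's condition. Then
$$
\A\cong\B\quad\text{if and only if}\quad \Ell(\A)\cong\Ell(\B),
$$
and every isomorphism of the invariants is induced by an isomorphism of the algebras.}
\vspace{0.2cm}

The algebras so classified are neither nuclear nor $\mathcal Z$-stable. Their factors need not be simple, and may be commutative or finite dimensional. The proof has two parts. Let $\Sc$ be the C$^*$-algebra of a free semicircular sequence. First, every tracial free product $\A$ with Avitzour's condition, whether or not its factors are nuclear, satisfies (see {\bf Theorem 3.1})
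$$
\A\cong\A*\Sc.
$$
Second, if the factors are nuclear and satisfy the UCT, then (see {\bf Theorem 5.1})
$$
\A*\Sc\cong\D*\Sc,
$$
where $\D$ is a simple nuclear C$^*$-algebra depending only on $\Ell(\A)$.

The idea of using trace-preserving flows that move a long word and hardly move its letters is due to \cite{OAI}; see also \cite{Shl,Cyc}. The new point in Theorem 3.1 is a damping argument. We turn a circular element through a small angle towards each of many long words in succession, and the errors average out in operator norm. This works even for $\mathbb C^2*\mathbb C^3$. Theorem 5.1 combines an intertwining by outer automorphisms with the trace-kernel method of Schafhauser \cite{Sch} and of Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}.

Theorem 5.2 applies to every nontrivial free product of countable amenable groups other than $\Z_2*\Z_2$. For instance (see {\bf Theorem 6.1}),
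$$
C_r^*(\mathbb F_2)\cong C_r^*(BS(1,2)*\Z),\qquad
C_r^*(\Z^3*\mathbb F_2)\cong C_r^*(\Z^2*\Z^2*\Z^2).
$$
So torsion-free groups, and even free groups, can fail to be C$^*$-superrigid (see \cite{ER} for this notion). For a free product of finite groups the complete invariant consists of two integers (see {\bf Theorem 6.2}). It gives
$$
C_r^*(\Z_2*\Z_3)\cong C_r^*(\Z_2*S_3),
$$
although the Hadwin--Shen dimensions of the factors add up to $7/6$ on the left and to $4/3$ on the right.

Section 2 fixes the notation and states the results that we quote. Section 3 proves the absorption theorem. Section 4 treats embeddings of nuclear algebras into algebras such as $\A*\Sc$. The classification is completed in Section 5 and applied in Section 6.

\section{Definitions and preliminaries}

\subsection{Reduced free products}

A {\em tracial algebra} is a separable unital C$^*$-algebra with a fixed faithful tracial state, always written $\tau$. An {\em embedding} is a unital trace-preserving $*$-homomorphism, and automorphisms preserve the trace. The symbol $*$ between algebras means the reduced free product.

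A {\em reduced word} in $\A_1*\A_2$ is a product of trace zero letters taken alternately from $\A_1$ and $\A_2$. The empty word is $1$. The product $vw$ of two reduced words is a linear combination of reduced words obtained by merging and cancelling letters at the junction. Each of these either begins in the same algebra as $v$ and ends in the same algebra as $w$, or is what remains of the longer word when the shorter one has been cancelled entirely. In particular
\begin{equation}\label{pair}
\tau(v_r\cdots v_1w_1\cdots w_s)=\delta_{rs}\prod_i\tau(v_iw_i).
\end{equation}

\begin{definition}
A free product $*_i\A_i$ satisfies Avitzour's condition if its factors can be divided into two families, with free products $\A'$ and $\A''$, such that there are unitaries $a\in\A'$ and $b,c\in\A''$ with
$$
\tau(a)=\tau(b)=\tau(c)=\tau(c^*b)=0.
$$
\end{definition}

Semicircular elements have mean $0$ and variance $1$. A circular element is $z=x+iy$ with $x,y$ free semicircular. If $z$ is circular and free from $\B$, then so is $zw$ for each unitary $w\in\B$. We write $\Sc$ for the free product of countably many copies of $(C[0,1],dt)$. It is also generated by a free semicircular sequence, or by a free circular sequence.

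\subsection{Invariants}

We extend $\tau$ to matrices without normalization. We write $U_\infty(\A)$ for the stable unitary group and $\uK(\A)$ for $K$-theory with coefficients in $\Z$ and in all $\Z/n$. The group $\overline K_1^{alg}(\A)$ is the quotient of $U_\infty(\A)$ by the closure of its commutator subgroup. The {\em total invariant} $\uK T(\A)$ of \cite{CGSTW} consists of $\uK(\A)$, $[1]$, $\overline K_1^{alg}(\A)$, the continuous affine functions on the trace space, and the natural maps between them. It is a functor on unital C$^*$-algebras, and inner automorphisms act trivially on it.

If $\A$ has a unique trace, there is a natural exact sequence \cite{Th1}
\begin{equation}\label{det}
0\to\mathbb R/\overline{\tau_*K_0(\A)}\to\overline K_1^{alg}(\A)\to K_1(\A)\to0,
\end{equation}
in which $\frac1{2\pi}\sum_j\tau(h_j)$ is sent to the class of $e^{ih_1}\cdots e^{ih_k}$. By the five lemma, an embedding between algebras with unique traces that is an isomorphism on $K_*$ is an isomorphism on $\uK T$.

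\begin{definition}
A tracial algebra is regular if it is simple and infinite dimensional, and has a unique trace, stable rank one and strict comparison. The last condition means that $d_\tau(e)<d_\tau(f)$ implies $e\precsim f$ for positive matrices $e,f$ over the algebra, where $d_\tau(e)=\lim\tau(e^{1/n})$.
\end{definition}

We use the following known facts.

\smallskip
\noindent{\bf (F1)} A free product with Avitzour's condition is simple with a unique trace \cite{Av}, and has stable rank one \cite{DHR}. For every tracial algebra $\B$, the algebra $\B*\Sc$ also has strict comparison \cite{Rob}, so it is regular. In an algebra of stable rank one, $U/U_0\cong K_1$ \cite{Rie}.

\smallskip
\noindent{\bf (F2)} For tracial algebras, $K_1(*_i\A_i)=\bigoplus_iK_1(\A_i)$, and $K_0(*_i\A_i)$ is $\bigoplus_iK_0(\A_i)$ with the classes of the units identified \cite{Ger,FG}. In particular the inclusion identifies $\Ell(\B)$ with $\Ell(\B*\Sc)$.

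\smallskip
\noindent{\bf (F3)} Call $\D$ a {\em model} if it is unital, separable, simple, nuclear and $\mathcal Z$-stable, satisfies the UCT, and has a unique trace. Models are regular \cite{Ror}. For every tracial algebra $\A$ there is a model with $\Ell(\D)\cong\Ell(\A)$ \cite{Ell}. Every automorphism of $\uK T(\D)$ is induced by an embedding $\D\to\D$ \cite{CGSTW}; see also \cite{GLN}.

\subsection{Absorbing representations}

Let $\A$ be separable and nuclear, and let $\I$ be separable and stable, with multiplier algebra $M(\I)$. An extension of $\A$ by $\I$ is {\em absorbing} if adding a split extension does not change it up to strong unitary equivalence. A representation $\phi\colon\A\to M(\I)$ is absorbing if its extension is. Then $\phi\oplus\theta$ is approximately unitarily equivalent to $\phi$ for every representation $\theta$ \cite{Th2}. Two representations $\phi,\psi$ that agree modulo $\I$ define a class $[\phi,\psi]\in KK(\A,\I)$.

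\smallskip
\noindent{\bf (F4)} An extension $0\to\I\to\E\to\A\to0$ is absorbing if it absorbs the zero extension and $\overline{x\I x^*}$ is stable and full in $\I$ for all $x\in\E\setminus\I$ \cite{EK,Gab}.

\smallskip
\noindent{\bf (F5)} If $\psi$ is absorbing, every element of $KK(\A,\I)$ has the form $[\phi,\psi]$ \cite{Th2,CGSTW}.

\smallskip
\noindent{\bf (F6)} Suppose that $\A$ satisfies the UCT and $[\phi,\psi]$ induces zero on $\uK(\A)$. Then, for each finite $F\subset\A$ and $\epsilon>0$, there are a representation $\theta$ and a unitary in $1+M_2(\I)$ that conjugates $\phi\oplus\theta$ to within $\epsilon$ of $\psi\oplus\theta$ on $F$ \cite{DE,Dad}.

\smallskip
\noindent{\bf (F7)} The functor $KK(\A,\cdot)$ has a natural six-term exact sequence for every extension of separable C$^*$-algebras \cite{Sk}.

\subsection{Intertwining by automorphisms}

Let $\Aut_0(\M)$ be the group of automorphisms of $\M$ that act trivially on $K_*(\M)$. Elliott's intertwining arguments work with this group in place of the inner automorphisms. Limits of maps are always pointwise norm limits.

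\begin{lemma}
Let $\M$ and $\N$ be tracial algebras.

(i) Let $\A\subset\M$ be a unital C$^*$-subalgebra. Suppose that for all finite $F\subset\A$, $G\subset\M$ and $\epsilon>0$, some $\gamma\in\Aut_0(\M)$ moves $F$ by less than $\epsilon$ and maps $G$ to within $\epsilon$ of $\A$. Then there is an isomorphism $\A\to\M$ that agrees with the inclusion on $K_*$.

(ii) Let $\Phi\colon\M\to\N$ and $\Psi\colon\N\to\M$ be embeddings with $\Psi\Phi\in\overline{\Aut_0(\M)}$ and $\Phi\Psi\in\overline{\Aut_0(\N)}$. Then there is an isomorphism $\M\to\N$ that agrees with $\Phi$ on $K_*$.
\end{lemma}

\begin{proof}
(i) Let $(a_j)$ and $(b_j)$ be dense in $\A$ and $\M$. Choose inductively $\gamma_n$ and $a_{j,n}\in\A$, $j\le n$, with $\|\gamma_n\cdots\gamma_1(b_j)-a_{j,n}\|<2^{-n}$, in such a way that $\gamma_n$ moves $a_1,\ldots,a_n$ and all earlier $a_{j,n'}$ by less than $2^{-n}$. Then $\gamma_1^{-1}\cdots\gamma_n^{-1}$ converges on $\A$ to an embedding $\beta$. Since $\|\beta(a_{j,n})-b_j\|\le2^{1-n}$, it is onto.

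(ii) Let $\Phi'=\beta\Phi\alpha$ with $\alpha\in\Aut_0(\M)$ and $\beta\in\Aut_0(\N)$, and let $F\subset\M$ be finite. Choose $\gamma\in\Aut_0(\M)$ close to $\Psi\Phi$ on $\alpha(F)$, and put $\Psi'=\alpha^{-1}\gamma^{-1}\Psi\beta^{-1}$. Then $\Psi'\Phi'$ is close to the identity on $F$. The same step applies with $\Phi$ and $\Psi$ exchanged. Alternate the two steps, with summable tolerances and with increasing finite sets that have dense union and contain the previous images. The resulting sequences $\Phi_n$ and $\Psi_n$ converge to mutually inverse maps.
\end{proof}

\section{Absorption of semicircular systems in free products}

In this section we prove that $\A\cong\A*\Sc$ under Avitzour's condition. Nuclearity is not used.

\subsection{Trace-preserving flows}

A $*$-derivation of an algebraic free product may be prescribed separately on the factors.

\begin{lemma}
Let $X=X^*\in\B_1*\B_2$ be a linear combination of reduced words of odd length. Let $\delta$ be the derivation of the algebraic free product that equals $i[X,\cdot\,]$ on $\B_1$ and $0$ on $\B_2$. Then $\tau\circ\delta=0$.
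\end{lemma}

\begin{proof}
The functional $\tau\circ\delta$ vanishes on $\B_1$, on $\B_2$ and on commutators. Modulo commutators, a reduced word of odd length at least $3$ is a combination of shorter reduced words. So it suffices to treat a reduced word $w$ of even length. Then $\tau(\delta w)$ is a sum of terms $\pm i\tau(Xw')$, where $w'$ is a cyclic rotation of $w$. Each $w'$ is reduced and of even length, so these terms vanish by \eqref{pair}.
\end{proof}

\begin{lemma}
Let $\M=\B_1*\B_2*C^*(z)$ with $z$ circular, and let $\M_0$ be the $*$-algebra generated by $\B_1,\B_2,z$. Let $X=X^*\in\M_0$, and let $W$ be a product of unitaries from $\B_1\cup\B_2$. Define a $*$-derivation of $\M_0$ by
$$
\delta|_{\B_1}=i[X,\cdot\,],\qquad\delta|_{\B_2}=0,\qquad\delta(z)=-W.
$$
If $\tau\circ\delta=0$, there is a one-parameter group $\alpha_t=e^{t\delta}$ in $\Aut_0(\M)$ with $\frac d{dt}\alpha_t(p)=\alpha_t(\delta p)$ for $p\in\M_0$. The same holds with $z$ and $W$ omitted.
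\end{lemma}

\begin{proof}
Fix a formally self-adjoint expression for $X$. For $u,z'\in\M$, obtain $X(u,z')$ and $W(u)$ by replacing each letter $e\in\B_1$ by $ueu^*$, and $z$ by $z'$. The system
$$
\dot u=iX(u,z')u,\qquad\dot z'=-W(u),\qquad u(0)=1,\quad z'(0)=z
$$
is polynomial on a real Banach space, so its solution is real analytic. Since $X(u,z')$ is self-adjoint, $u$ is unitary. Hence $\|\dot z'\|=1$, and the solution exists for all time.

The substitution now defines $*$-homomorphisms $\alpha_t\colon\M_0\to\M$ with $\frac d{dt}\alpha_t(p)=\alpha_t(\delta p)$. The analytic function $\tau(\alpha_t(p))$ has derivatives $\tau(\delta^kp)=0$ at $0$, so it is constant. As $\tau$ is faithful, $\alpha_t$ is isometric and extends to $\M$. Finally, $\alpha_s\alpha_t(p)$ and $\alpha_{s+t}(p)$ are analytic in $t$ with the same derivatives at $0$. Thus $(\alpha_t)$ is a continuous group of automorphisms.
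\end{proof}

\subsection{Some lemmas on long words}

For finitely many scalars $c_i$ and unitaries $u_i$ in a tracial algebra $\A$, put
$$
\Gamma(c_i,u_i)=\Big(\sum_{i,j}|c_ic_j\,\tau(u_i^*u_j)|\Big)^{1/2}.
$$
This number is unchanged if the $u_i$ are replaced by their adjoints or are multiplied on either side by a fixed unitary. If $\A\subset B(H)$, we say that a projection $E\in B(H)$ is {\em scalar on} $F\subset\A$ if $EuE=\tau(u)E$ for $u\in F$.

\begin{lemma}
Let $u_i,v_i\in\A\subset B(H)$ be unitaries and let $T,T_i\in B(H)$.

(i) If $E$ is scalar on $\{u_i^*u_j\}$, then $\|\sum c_iu_iET_i\|\le\Gamma(c_i,u_i)\max\|T_i\|$.

(ii) If in addition $E'$ is scalar on $\{v_iv_j^*\}$ and $(1-E)T(1-E')=0$, then
$$
\Big\|\sum c_iu_iTv_i\Big\|\le\|T\|\big(\Gamma(c_i,u_i)+\Gamma(c_i,v_i)\big).
$$

(iii) The estimate in (ii) holds in $\A*\B$ for each $T\in\B$ of trace zero.
\end{lemma}

\begin{proof}
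For (i), multiply the sum on the left by its adjoint. For (ii), write $T=ET+(1-E)TE'$ and use (i) twice. For (iii), let $E=E'$ project onto the span of the reduced words in $L^2(\A*\B)$ that begin in $\B$.
\end{proof}

For the rest of the section, $\A=\A_1*\A_2$, and $a\in\A_1$, $b,c\in\A_2$ are as in Definition 2.1. Let $\A_{(L)}$ be the span of the reduced words of length at most $L$. Let $\mathcal W$ be the span of the nonempty reduced words that begin and end in $\A_2$. The next lemma is a variant of an argument in \cite{Av,DHR}.

\begin{lemma}
Put $V=(ab)^Lac$, $P=Vab$ and $P'=Vac$. For $u\in\A_{(L)}$, the elements $P^*uP-\tau(u)$, $P'^*uP'-\tau(u)$ and $P'^*uP$ lie in $\mathcal W$.
\end{lemma}

\begin{proof}
Since $P'^*P=c^*b\in\mathcal W$, it suffices to show that $V^*uV\in\mathcal W$ when $\tau(u)=0$. Let $p=(ab)^L$. Then $up$ is a combination of reduced words $w$ of length between $L$ and $3L$ whose last $L$ letters are those of $p$. Modulo $\mathcal W$, the product $p^*w$ is therefore a multiple of a final segment of $p$ or of an initial segment of $p^*$. Segments of odd length lie in $\mathcal W$. So $p^*up$ is, modulo $\mathcal W$, a combination of powers $(ab)^d$, $d\in\Z$. The power $d=0$ does not occur, because $\tau(p^*up)=0$. Now $(ac)^*\mathcal Wac\subset\mathcal W$, and
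$$
(ac)^*(ab)^dac=(c^*b)(ab)^{d-1}ac\in\mathcal W\qquad(d\ge1).
$$
The negative powers are handled by taking adjoints.
\end{proof}

Let $W=x_1\cdots x_n$ be a reduced word of odd length with unitary letters and $x_1\in\A_1$. For $0\le j,l\le n$ we write
\begin{gather*}
m=n+1,\qquad p_j=x_1\cdots x_j,\qquad q_j=x_{j+1}\cdots x_n,\\
g_{jl}=p_jp_l^*,\qquad c_{jl}=(-1)^{j+l}/m.
\end{gather*}
Note that $g_{jj}=1$ and $\tau(g_{jl})=0$ for $j\ne l$.

\begin{lemma}
For every $L\ge1$ there is such a word $W=W_L$, with $m\ge L$, that has the following properties.

(a) $\Gamma(c_{jl},g_{jl})\le10$.

(b) For $u\in\A_{(L)}$, each of the sums
$$
\frac1m\sum_{j\ne l}|\tau(up_jp_l^*)|,\qquad
\frac1m\sum_{j\ne l}|\tau(uq_l^*q_j)|,\qquad
\frac1m\sum_{j,l}|\tau(up_jq_l)|
$$
is at most $\|u\|/L$.

(c) There are projections $E,E'$ on $L^2(\A)$, scalar on $\A_{(L)}$, such that $(1-E)W(1-E')=0$.
\end{lemma}

\begin{proof}
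Take $W=PUP'^*$, where $U=a\beta_1a\beta_2\cdots a\beta_Na$, each $\beta_i$ is $b$ or $c$, and $N$ is large. Below, $K$ denotes constants depending only on $L$.

(c) Let $E_1$ project onto the span of the reduced words that begin in $\A_1$. Then $E_1\mathcal WE_1=0$ and $(1-E_1)U(1-E_1)=0$. By Lemma 3.4 we can take $E=PE_1P^*$ and $E'=P'E_1P'^*$.

(b) Suppose that the cuts $j$ and $l$ both lie strictly inside $U$. By Lemma 3.4, the elements $p_l^*(u-\tau(u))p_j$, $q_j(u-\tau(u))q_l^*$ and $q_lup_j$ are combinations of nonempty reduced words. So the corresponding terms vanish. Also $\tau(vuw)=0$ for reduced words $v,w$ whose lengths differ by more than $L$. Hence each sum has at most $K$ nonzero terms, and (b) holds for large $N$.

(a) Choose the $\beta_i$ independently and uniformly at random. We have
$$
m^2\,\Gamma(c_{jl},g_{jl})^2=\sum_{j,j',l,l'}\big|\tau\big((p_j^*p_{j'})(p_{l'}^*p_l)\big)\big|.
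$$
Each of the two factors is a subword of $W$ or the adjoint of one. The terms with $(j,j')=(l,l')$ contribute $m^2$. By \eqref{pair}, any other nonzero term has $|j-j'|=|l-l'|=r$ for some $r$, and is a product over $r$ pairs of letters. The positions of these letters are matched by a nontrivial translation or by a reflection. So each position occurs in at most two pairs, and at most one position is paired with itself.

If $k$ of the pairs consist of two distinct random letters, then at least $k/3$ of them are mutually disjoint, hence independent. Since $b$ and $c$ are orthonormal, Bessel's inequality bounds the expected modulus of the trace of each such pair by $2^{-1/2}$. The term therefore has expectation at most $2^{-k/6}$.

For each $r$ there are at most $4m^2$ terms, and $k\ge\lfloor r/2\rfloor-1$ when both subwords lie in $U$. There are at most $Km$ remaining terms for each $r$, and for them $k\ge\lfloor r/2\rfloor-K$. Thus the expectation of the whole sum is at most
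$$
m^2+4m^2\sum_{r\ge0}2^{-(\lfloor r/2\rfloor-1)/6}+Km\le84m^2+Km.
$$
For large $N$, some choice of the $\beta_i$ gives (a).
\end{proof}

\subsection{The derivation attached to a long word}

Let $\M=\A*C^*(z)$ with $z$ circular, and let $\M_0$ be the $*$-algebra generated by $\A_1,\A_2,z$. For $W=W_L$, the element $\zeta=zW^*$ is circular and free from $\A$. Write $\zeta=x+iy$ with $x,y$ self-adjoint, and put
$$
X=\frac1m\sum_{l=0}^n(-1)^lp_l^*yp_l.
$$
Define the $*$-derivation $\delta=\delta_L$ of $\M_0$ by
$$
\delta|_{\A_1}=i[X,\cdot\,],\qquad\delta|_{\A_2}=0,\qquad\delta(z)=-W.
$$
We use $\mu,\nu$ for pairs of indices. The Leibniz rule gives
\begin{equation}\label{Zr}
\delta(p_r)=iZ_rp_r,\qquad Z_r=\sum_{\nu\in\Lambda_r}c_\nu g_\nu yg_\nu^*.
\end{equation}
Here $\Lambda_r$ is the set of pairs $(j,l)$ with $j\le r$ if $r$ is odd, and with $j\le r-1$ if $r$ is even. Put $Z=Z_n$, which is the sum over all pairs. Since $\delta(W)=iZW$ and $iy=\frac12(zW^*-Wz^*)$, we get
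\begin{equation}\label{second}
\delta^2(z)=-\tfrac12z-R_L,
\end{equation}
where
$$
R_L=\frac12\sum_{j\ne l}c_{jl}\,(p_jp_l^*)\,z\,(q_l^*q_j)-\frac12\sum_{j,l}c_{jl}\,(p_jq_l)\,z^*\,(p_lq_j).
$$
The four families of unitaries in $R_L$ are $g_{jl}$, $W^*g_{jl}^*W$, $g_{jl}W$ and $g_{jl}^*W$. So each has $\Gamma\le10$.

\begin{lemma}
$\tau\circ\delta=0$.
\end{lemma}

\begin{proof}
The algebra $\M_0$ is also freely generated by $\A_1,\A_2,\zeta$, and $\delta(\zeta)=-1-i\zeta Z$. Write $\delta=\delta'+\delta''$, where $\delta'(\zeta)=0$ and $\delta''$ vanishes on $\A_1\cup\A_2$. In $\A_1*(\A_2*C^*(\zeta))$, each $p_l^*yp_l$ is a reduced word of odd length. So $\tau\circ\delta'=0$ by Lemma 3.1.

To treat $\delta''$, adjoin a free semicircular element $\tilde y$, and let $\tilde Z$ be $Z$ with $y$ replaced by $\tilde y$. Consider two derivations that vanish on $\A_1\cup\A_2$:
$$
\sigma(\zeta)=-i\zeta\tilde Z,\quad\sigma(\tilde y)=0;\qquad
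\rho(x)=0,\quad\rho(y)=\tilde y,\quad\rho(\tilde y)=-y.
$$
They generate the automorphisms $\zeta\mapsto\zeta e^{-it\tilde Z}$ and the rotations of $(y,\tilde y)$. Hence $\tau\circ\sigma=\tau\circ\rho=0$, and so $\tau\circ[\sigma,\rho]=0$. We compute
$$
[\sigma,\rho](\zeta)=-\tilde y\tilde Z-i\zeta Z.
$$
The trace-preserving conditional expectation $\mathbb E$ onto $\M$ satisfies
$$
\mathbb E(\tilde y\tilde Z)=\sum_\nu c_\nu\tau(g_\nu)g_\nu^*=1.
$$
Therefore $\delta''=\mathbb E\circ[\sigma,\rho]$ on $\M_0$, and $\tau\circ\delta''=0$.
\end{proof}

\begin{lemma}
There is an absolute constant $C$ such that the following hold.

(i) $\|\delta_L(u)\|\to0$ as $L\to\infty$, for each $u$ in the algebra generated by $\A_1$ and $\A_2$.

(ii) $\limsup_{L'\to\infty}\|\delta_{L'}(R_L)\|<C$ for every $L$.

(iii) If each of $L_1,\ldots,L_k$ is large enough in terms of its predecessors, then $\|\sum_i\lambda_iR_{L_i}\|\le C\sqrt k$ whenever $|\lambda_i|\le1$.

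(iv) $\|\delta_L^3(z)\|\le C$ for every $L$.
\end{lemma}

\begin{proof}
(i) The $p_l$ are orthonormal, so $\|X\|\le4/\sqrt m$ by Lemma 3.3(iii).

(ii) By (i), $\delta_{L'}(R_L)$ differs by $o(1)$ from the result of substituting $-W_{L'}$ for $z$ in $R_L$. For large $L'$ this has norm at most $20$, by Lemma 3.5(c) and Lemma 3.3(ii).

(iii) Collect the terms of $\sum\lambda_iR_{L_i}$ containing $z$, and those containing $z^*$, and apply Lemma 3.3(iii) to each sum. In each of the four resulting quantities $\Gamma^2$, the pairs of terms from the same $R_{L_i}$ contribute at most $25k$ in all. By Lemma 3.5(b), the pairs formed from $R_{L_i}$ and its predecessors contribute at most $1$ when $L_i$ is large.

(iv) We have $\delta^3(z)=-i\delta(Z)W+Z^2W$. Identify $L^2(\M)$ with the Fock space $\bigoplus_{k\ge0}L^2(\A)\otimes(\mathbb C^2\otimes L^2(\A))^{\otimes k}$, so that
$$
x=\ell_1+\ell_1^*,\qquad y=\ell_2+\ell_2^*,\qquad
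\ell_i^*u\ell_j=\delta_{ij}\tau(u)\quad(u\in\A).
$$
The projections $\ell_i\ell_i^*$ are scalar on $\A$. By Lemma 3.3(i), for $\ell\in\{\ell_1,\ell_2\}$, any unitary $v\in\A$ and any operators $T_\mu$,
\begin{equation}\label{row}
\Big\|\sum_\mu c_\mu g_\mu v\,\ell\,T_\mu\Big\|\le10\max_\mu\|T_\mu\|.
\end{equation}
Write $Z_r=Y_r+Y_r^*$ with $Y_r=\sum_{\nu\in\Lambda_r}c_\nu g_\nu\ell_2g_\nu^*$. Then $\|Z_r\|\le20$, and it remains to bound $\delta(Z)$.

For $g=g_{jl}$, formula \eqref{Zr} and the value of $\delta(\zeta)$ give
$$
\delta(gyg^*)=i[Z_j,gyg^*]-ig[Z_l,y]g^*-\tfrac12g(\zeta Z+Z\zeta^*)g^*.
$$
Thus $\delta(Z)$ is a fixed linear combination of the following sums over $\mu=(j,l)$ and of their adjoints:
$$
\Sigma_1=\sum_\mu c_\mu g_\mu(\ell_2+\ell_2^*)g_\mu^*Z_j,\qquad
\Sigma_2=\sum_\mu c_\mu g_\mu(\ell+\ell^*)Z_rg_\mu^*.
$$
In $\Sigma_2$ we have $\ell\in\{\ell_1,\ell_2\}$, and either $r=l$ throughout or $r=n$ throughout. In both sums, the part coming from the creation operator in the parentheses has norm at most $200$ by \eqref{row}. We split the other part according to $Z_r=Y_r+Y_r^*$.

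In $\Sigma_1$, the part with $Y_j$ equals $\sum_\mu\sum_{\nu\in\Lambda_j}c_\mu c_\nu\tau(g_\mu^*g_\nu)g_\mu g_\nu^*$. It has norm at most $100$ by Lemma 3.5(a). The adjoint of the part with $Y_j^*$ is
$$
\sum_\nu c_\nu g_\nu\ell_2g_\nu^*\sum_{\mu:\,\nu\in\Lambda_j}c_\mu g_\mu\ell_2g_\mu^*.
$$
It has norm at most $100$ by two applications of \eqref{row}.

In $\Sigma_2$, the operator $\ell^*Y_r$ is a scalar that does not depend on $j$. Since $\sum_{j=0}^n(-1)^j=0$, the part with $Y_r$ vanishes. The adjoint of the part with $Y_r^*$ is $T=\sum_\mu c_\mu g_\mu Y_r\ell g_\mu^*$, and
$$
T^*T=\sum_{\nu,\nu'}c_\nu c_{\nu'}\,\tau(g_\nu g_{\nu'}^*)\,T_\nu^*T_{\nu'},\qquad
T_\nu=\sum_{\mu:\,\nu\in\Lambda_r}c_\mu g_\mu g_\nu\ell g_\mu^*.
$$
By \eqref{row}, $\|T_\nu\|\le10$. Hence $\|T\|\le100$ by Lemma 3.5(a).
\end{proof}

\subsection{Damping a circular element}

\begin{proposition}
For every finite $F\subset\A$ and $\epsilon>0$, there is $\gamma\in\Aut_0(\A*C^*(z))$ that moves $F$ by less than $\epsilon$ and satisfies $\dist(\gamma(z),\A)<\epsilon$.
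\end{proposition}

\begin{proof}
Call a pair $(\lambda,\eta)\in[0,1]\times[0,\infty)$ {\em attainable} if, for all $F$ and $\epsilon$, some $\gamma\in\Aut_0(\M)$ moves $F$ by less than $\epsilon$ and satisfies
$$
\dist(\gamma(z)-\lambda z,\A)<\eta+\epsilon.
$$
If $(\lambda,\eta)$ and $(\lambda',\eta')$ are attainable, so is $(\lambda\lambda',\eta+\lambda\eta')$. Indeed, first choose $\gamma$ and an element $u\in\A$ approximating $\gamma(z)-\lambda z$. Then choose $\gamma'$ nearly fixing $F\cup\{u\}$, and take $\gamma'\gamma$. Consequently, if $(\lambda,\eta)$ is attainable and $\lambda<1$, then $(\lambda^N,\eta/(1-\lambda))$ is attainable for every $N$. So it suffices to find attainable pairs with $\eta/(1-\lambda)$ arbitrarily small.

Fix $k$, and put $t=k^{-3/2}$ and $\theta=1-t^2/4$. By Lemmas 3.2 and 3.6, the automorphisms $\alpha_i=\exp(t\delta_{L_i})$ exist for any $L_1,\ldots,L_k$. Taylor's formula, \eqref{second} and Lemma 3.7(iv) give
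$$
\big\|\alpha_i(z)-\theta z+tW_{L_i}+\tfrac12t^2R_{L_i}\big\|\le Ct^3.
$$
Recall that $\|e^{t\delta}(p)-p\|\le t\|\delta p\|$. By Lemma 3.7(i) and (ii), we can choose the $L_i$ successively so that each $\alpha_i$ moves $F$ by less than $\epsilon/k$, Lemma 3.7(iii) applies, and
$$
\|\alpha_{i'}(W_{L_i})-W_{L_i}\|\le t^2,\qquad
\|\alpha_{i'}(R_{L_i})-R_{L_i}\|\le Ct\qquad(i<i').
$$
Let $\gamma=\alpha_k\cdots\alpha_1$. With absolute implied constants,
\begin{align*}
\gamma(z)&=\theta^kz-\sum_{i=1}^k\theta^{i-1}\alpha_k\cdots\alpha_{i+1}\big(tW_{L_i}+\tfrac12t^2R_{L_i}\big)+O(kt^3)\\
&=\theta^kz-t\sum_{i=1}^k\theta^{i-1}W_{L_i}+O\big(\sqrt k\,t^2+k^2t^3\big).
\end{align*}
The last sum lies in $\A$, and $k^2t^3=\sqrt k\,t^2$. So $(\theta^k,\eta)$ is attainable with $\eta=O(\sqrt k\,t^2)$. Since $1-\theta^k\ge kt^2/8$, we have $\eta/(1-\theta^k)=O(k^{-1/2})$.
\end{proof}

\subsection{Conclusion}

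\begin{theorem}
Let $\A$ be a free product of tracial algebras that satisfies Avitzour's condition. Then there is an isomorphism $\A\to\A*\Sc$ that agrees with the inclusion on $K_*$.
\end{theorem}

\begin{proof}
Let $z_1,z_2,\ldots$ be free circular generators of $\Sc$. Fix a finite $F\subset\A$ and $r\ge1$. For $j=1,\ldots,r$ in turn, Proposition 3.1 gives an automorphism $\gamma_j$ of $\A*C^*(z_j)$ that maps $z_j$ close to some $u_j\in\A$ and nearly fixes $F\cup\{u_1,\ldots,u_{j-1}\}$. Extend $\gamma_j$ by fixing the other $z_i$. Then $\gamma_r\cdots\gamma_1$ nearly fixes $F$ and maps each $z_j$, $j\le r$, close to $u_j$. Any finite subset of $\A*\Sc$ is approximated by $*$-polynomials in $F$ and $z_1,\ldots,z_r$, once $F$ and $r$ are large. So Lemma 2.1(i) applies.
\end{proof}

\section{Embeddings of nuclear C$^*$-algebras into regular algebras}

In this section $\A$ is a nuclear tracial algebra satisfying the UCT, and $\M$ is regular. The classification of embeddings in \cite{CGSTW} requires a $\mathcal Z$-stable codomain, so we prove the version that we need. The method is that of \cite{Sch,CGSTW}. That stabilization can be removed from $KK$-uniqueness is a theorem of Szab\'o \cite{Sz}; we include a direct argument for the approximate form. See also \cite{HW} for embeddings into II$_1$ factors.

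\subsection{The trace-kernel extension}

Let $\B=\M_\omega$ be the norm ultrapower along a free ultrafilter $\omega$ on a countable set, with its limit trace $\tau$. Put $\J=\{e\in\B:\tau(e^*e)=0\}$. By Kaplansky's density theorem, $\B/\J$ is the tracial ultrapower of the II$_1$ factor generated by $\M$. Thus
\begin{equation}\label{Kfactor}
K_0(\B/\J)=\mathbb R,\qquad K_1(\B/\J)=0,\qquad K_*(\B/\J;\Z/n)=0.
\end{equation}
By Connes' theorem \cite{Con}, $\A$ generates a hyperfinite von Neumann algebra in its tracial representation. So there is an embedding $\A\to\B/\J$, and it is unique up to unitary equivalence.

Stable rank one and strict comparison with respect to $\tau$ pass to $\B$. In particular $e\precsim f$ for positive matrices $e,f$ over $\B$ with $\tau(e)=0<\tau(f)$.

\begin{lemma}
Every separable subset of $\B$ lies in a separable unital C$^*$-subalgebra $\E$ such that, with $\I=\E\cap\J$, the following hold.

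(i) The maps $\uK(\I)\to\uK(\J)$ and $K_*(\E/\I)\to K_*(\B/\J)$ are injective, and $K_0(\E/\I)$ is divisible.

(ii) The ideal $\I$ is stable. For every embedding $\pi\colon\A\to\E/\I$, the pullback of $M_2(\E)\to M_2(\E/\I)$ along $\pi\oplus0$ is an absorbing extension of $\A$ by $M_2(\I)$.
\end{lemma}

\begin{proof}
Take $\E$ to be the closure of an increasing sequence of separable subalgebras, the first of which meets $\J$ nontrivially. At each stage, adjoin countably many elements that witness the $K$-theoretic relations required in (i) and the comparisons $e\precsim f$ for dense sets of pairs. Continuity of $K$-theory gives (i). We also obtain $e\precsim f$ over $\E$ for all positive matrices $e,f$ over $\E$ with $\tau(e)=0<\tau(f)$.

Let $x\in\E\setminus\I$ and $H=\overline{x\I x^*}$. Every $e\in\I_+$ satisfies $e\precsim xx^*$, so $H$ is full in $\I$. Let $e,e'\in H_+$ satisfy $e'e=e$; such elements $e$ are dense in $H_+$. The element $f=(1-e')xx^*(1-e')$ lies in $\overline{x\E x^*}\setminus\I$ and is orthogonal to $e$. Since $e\precsim f$, for each $\epsilon>0$ there is $v\in H$ with $v^*v=(e-\epsilon)_+$ and $vv^*e=0$. By the criterion of \cite{HR}, $H$ is stable. Taking $x=1$ shows that $\I$ is stable. The same argument applies in $M_2(\E)$, and $\pi\oplus0$ absorbs the zero extension. So (ii) follows from (F4).
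\end{proof}

Let $SU(\B)\subset U_\infty(\B)$ consist of the products $e^{ih_1}\cdots e^{ih_k}$ with $h_j=h_j^*$ and $\sum\tau(h_j)=0$. It is a normal subgroup, and it contains every commutator of a unitary with an exponential.

\subsection{Uniqueness and existence in the ultrapower}

\begin{proposition}
Let $\phi,\psi\colon\A\to\B$ be embeddings. Suppose that $\uK(\phi)=\uK(\psi)$ and that $\phi(u)\psi(u)^*\in SU(\B)$ for all $u\in U_\infty(\A)$. Then $\phi$ and $\psi$ are unitarily equivalent.
\end{proposition}

\begin{proof}
Unitaries of $\B/\J$ lift to exponentials. After conjugating $\psi$ by an exponential, which preserves the hypotheses, we may assume that $\phi=\psi$ modulo $\J$. Choose $\E$ as in Lemma 4.1 containing both ranges. Put $\I'=M_2(\I)$, $\phi'=\phi\oplus0$ and $\psi'=\psi\oplus0$. These give absorbing representations in $M(\I')$ and a class $\lambda=[\phi',\psi']\in KK(\A,\I)$.

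We claim that $\lambda$ induces zero on $\uK(\A)$. By Lemma 4.1(i) this can be checked in $\uK(\J)$. The map induced into $\uK(\B)$ is $\uK(\phi)-\uK(\psi)=0$. By \eqref{Kfactor}, $\uK(\J)\to\uK(\B)$ is injective except possibly on $K_1$ with integer coefficients. There $\lambda$ sends $[u]$ to the class of
$$
\phi(u)\psi(u)^*=e^{ih_1}\cdots e^{ih_k},\qquad\sum\tau(h_j)=0.
$$
Modulo $\J$, the path $e^{ith_1}\cdots e^{ith_k}$, $0\le t\le1$, is a loop. Its class in $K_0(\B/\J)=\mathbb R$ is $\frac1{2\pi}\sum\tau(h_j)=0$. The class of the endpoint in $K_1(\J)$ is the boundary of this class, so it is zero. This proves the claim.

Fix a finite self-adjoint set $F\subset\A$ and $\epsilon>0$. By (F6), there are a representation $\theta$ and a unitary $1+w$, with $w\in M_2(\I')$, such that for $u\in F$
\begin{equation}\label{stable}
\big\|w\,(\phi'\oplus\theta)(u)-(\psi'\oplus\theta)(u)\,w-(\psi'(u)-\phi'(u))\oplus0\big\|<\epsilon.
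\end{equation}
Since $\phi'$ absorbs the infinite multiple of $\theta$, there are isometries $s_k\in M(\I')$ with $\|s_k\theta(u)-\phi'(u)s_k\|<\epsilon$ for $u\in F$ and $es_k\to0$ for $e\in\I'$. As $\psi'(u)-\phi'(u)\in\I'$, we also have $\limsup_k\|s_k\theta(u)-\psi'(u)s_k\|\le\epsilon$.

Let $r_k$ be the row $(1\ \ s_k)$, and put $v_k=1+r_kwr_k^*\in1+\I'$. For $e,e'\in M_2(\I')$ we have $er_k^*r_ke'\to ee'$, so the $v_k$ are asymptotically unitary. For large $k$ and $u\in F$, the element $v_k\phi'(u)-\psi'(u)v_k$ is within $O(\epsilon)$ of
$$
\phi'(u)-\psi'(u)+r_k\big(w\,(\phi'\oplus\theta)(u)-(\psi'\oplus\theta)(u)\,w\big)r_k^*,
$$
which has norm $O(\epsilon)$ by \eqref{stable}. These elements lie in $\I'$, so the estimates hold in $M_2(\B)$. Thus $\phi'$ and $\psi'$ are approximately unitarily equivalent in $M_2(\B)$. By a diagonal argument in the ultrapower, they are unitarily equivalent. The implementing unitary commutes with $1\oplus0$, and its corner conjugates $\phi$ to $\psi$.
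\end{proof}

\begin{proposition}
Let $\kappa\in KK(\A,\M)$ satisfy $\kappa_*[1]=[1]$ and $\tau_*\kappa_*=\tau_*$ on $K_0(\A)$. Then there is an embedding $\psi\colon\A\to\B$ that induces the same map $\uK(\A)\to\uK(\B)$ as $\kappa$.
\end{proposition}

\begin{proof}
Fix an embedding $\pi\colon\A\to\B/\J$. Choose $\E\supset\M$ as in Lemma 4.1 with $\pi(\A)\subset\E/\I$, and regard $\kappa$ as an element of $KK(\A,\E)$. By the UCT and Lemma 4.1(i), an element of $KK(\A,\E/\I)$ is determined by the induced map $K_0(\A)\to\mathbb R$. So $[\pi]$ is the image of $\kappa$. By (F7), the extension in Lemma 4.1(ii) has class zero. Being absorbing, it splits. We obtain a lift $\psi_0\colon\A\to M_2(\E)$ of $\pi\oplus0$, which is an absorbing representation.

By (F7) again, $\kappa-[\psi_0]$ comes from $KK(\A,\I)$. By (F5), there is a $*$-homomorphism $\psi_1\colon\A\to M_2(\E)$, equal to $\psi_0$ modulo $M_2(\I)$, with $[\psi_1]=\kappa$. In particular $[\psi_1(1)]=[1]$. Since $\B$ has stable rank one, there is a partial isometry $v$ with $v^*v=\psi_1(1)$ and $vv^*=1\oplus0$. Take $\psi=v\psi_1(\cdot)v^*$.
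\end{proof}

\subsection{Conclusion}

\begin{theorem}
Let $\A$ be a nuclear tracial algebra satisfying the UCT, and let $\M$ be regular.

(i) Two embeddings $\A\to\M$ that agree on $\uK T$ are approximately unitarily equivalent.

(ii) Every graded homomorphism $K_*(\A)\to K_*(\M)$ that preserves $[1]$ and $\tau_*$ is induced by an embedding.
\end{theorem}

\begin{proof}
(i) Let $\phi,\psi$ be the embeddings and let $u\in U_\infty(\A)$. By \eqref{det}, $\phi(u)\psi(u)^*=\prod e^{ih_j}$ with $s=\frac1{2\pi}\sum\tau(h_j)\in\overline{\tau_*K_0(\M)}$. By strict comparison, each class in $K_0(\M)$ with trace in $(0,1)$ is represented by a projection in $\M$. Hence $s=d+\tau(p)$ for an integer $d$ and a projection $p\in\B$. Multiplying by $e^{-2\pi i(d+p)}=1$ shows that $\phi(u)\psi(u)^*\in SU(\B)$. Now apply Proposition 4.1 and lift the unitary.

(ii) By the UCT the homomorphism is induced by some $\kappa\in KK(\A,\M)$. Let $\psi\colon\A\to\M_\omega$ be given by Proposition 4.2, and lift it to unital completely positive maps $\psi_n\colon\A\to\M$. The two coordinate projections of $\mathbb N^2$ give trace-preserving maps $j_1,j_2\colon\M_\omega\to\M_{\omega\otimes\omega}$ that agree on $\M$. Hence $\uK(j_1\psi)=\uK(j_2\psi)$. For $u\in U_\infty(\A)$ we can write $\psi(u)=v\prod e^{ih_j}$, where $v\in U_\infty(\M)$ represents $\kappa_*[u]$. It follows that $j_1\psi(u)\,j_2\psi(u)^*\in SU(\M_{\omega\otimes\omega})$. By Proposition 4.1, $j_1\psi$ and $j_2\psi$ are unitarily equivalent.

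This has the following consequence for each finite $F$ and $\epsilon>0$. For $\omega$-almost every $n$, the map $\psi_n$ is within $\epsilon$ on $F$ of a unitary conjugate of $\psi_{n'}$ for $\omega$-almost every $n'$. We can therefore choose $n_1,n_2,\ldots$ inductively so that unitary conjugates of the $\psi_{n_k}$ converge as fast as we please. Each $n_k$ may be taken in any prescribed member of $\omega$. So we can also require that $\psi_{n_k}$ be nearly multiplicative and nearly trace-preserving on the $k$th of a sequence of finite sets with dense union, and that it induce $\kappa_*$ on the first $k$ of a sequence of projections and unitaries representing $K_*(\A)$. The limit is the required embedding.
\end{proof}

\section{Classification of reduced free products}

Theorem 4.1 matches the factors of a free product one at a time, with a different unitary for each factor. We first show that such a family of conjugations can be approximated by one automorphism. In $C[0,1]$, the {\em standard unitary} is the Haar unitary $u(t)=e^{2\pi it}$.

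\subsection{Some lemmas on automorphisms}

The first lemma is an approximate Nielsen move, obtained from a flow of the kind used in \cite{OAI}.

\begin{lemma}
Let $\B$ be a tracial algebra, $v\in U_0(\B)$ and $\epsilon>0$. There are an automorphism $\nu$ of $\B*C[0,1]$ that fixes $\B$ pointwise and a scalar $\lambda\in\mathbb T$ such that $\|\nu(u)-\lambda uv\|<\epsilon$.
\end{lemma}

\begin{proof}
By composing automorphisms and removing scalars, we may assume that $v=e^{ih}$ with $h=h^*$ and $\tau(h)=0$. Put
$$
X=\sum_{k=1}^m\Big(1-\frac{k-1}m\Big)u^khu^{-k},\qquad
e=\frac1m\sum_{k=1}^mu^khu^{-k}.
$$
Then $u^*Xu-X=h-e$, and $\|e\|\le2\|h\|/\sqrt m$ by Lemma 3.3(iii). By Lemmas 3.1 and 3.2, the derivation equal to $i[X,\cdot\,]$ on $C[0,1]$ and to $0$ on $\B$ generates a flow $\alpha_t$ that fixes $\B$. We have $\frac d{dt}\alpha_t(u)=i\alpha_t(u)(h-\alpha_t(e))$. Therefore $\|\alpha_1(u)-ue^{ih}\|\le\|e\|$, and we take $m$ large.
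\end{proof}

From now on $\A=*_i\A_i$ is a finite or countable free product of tracial algebras. Let $\Sc_1,\Sc_2,\ldots$ be copies of $\Sc$, and let $u_i^{(j)}$ be the standard unitary of the $i$th free factor of $\Sc_j$.

\begin{lemma}
Let $v_1,\ldots,v_r$ be unitaries in $\A*\Sc_1$, and let $\epsilon>0$. There is $\beta\in\Aut_0(\A*\Sc_1*\Sc_2)$ that is within $\epsilon$ of $\Ad(u_i^{(2)}v_i)$ on the unit ball of $\A_i$, for each $i\le r$.
\end{lemma}

\begin{proof}
Distribute the free factors of $\Sc_1$ so that $\A*\Sc_1=*_i\B_i$ with $\B_i=\A_i*\Sc$. For any $i,j$ and any unitary $w\in\B_j$, there is an automorphism equal to $\Ad w$ on $\B_i$ and to the identity on the other factors. By (F2) it acts trivially on $K_*$. By (F1) and (F2), the classes of such unitaries $w$ generate $K_1(\A*\Sc_1)$. Composing these automorphisms, we obtain $\alpha\in\Aut_0(\A*\Sc_1)$ and unitaries $w_i$ with
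$$
\alpha|_{\A_i}=\Ad w_i,\qquad[w_i]=[v_i]\qquad(i\le r).
$$
By (F1), $v_iw_i^*\in U_0(\A*\Sc_1)$. Extend $\alpha$ by the identity on $\Sc_2$.

Apply Lemma 5.1 to each of the first $r$ factors of $\Sc_2$. This gives an automorphism $\nu$ that fixes $\A*\Sc_1$ and maps $u_i^{(2)}$ to within $\epsilon/2$ of a unimodular multiple of $u_i^{(2)}v_iw_i^*$. Let $\sigma$ be the automorphism that fixes $\Sc_1*\Sc_2$ and equals $\Ad u_i^{(2)}$ on each $\A_i$. Then $\beta=\nu\alpha\sigma$ equals $\Ad(\nu(u_i^{(2)})w_i)$ on $\A_i$, as required.
\end{proof}

\subsection{Replacing the factors by one nuclear algebra}

\begin{theorem}
Suppose that each $\A_i$ is nuclear and satisfies the UCT. Let $\D$ be a model, and let $\kappa\colon\Ell(\A)\to\Ell(\D)$ be an isomorphism. Then $\kappa$ is induced by an isomorphism $\A*\Sc\to\D*\Sc$.
\end{theorem}

\begin{proof}
Write $\Sc=\Sc_1*\Sc_2*\cdots$, and put $\M=\A*\Sc$ and $\N=\D*\Sc$. By Theorem 4.1(ii), there are embeddings $\iota_i\colon\A_i\to\D$ that induce the composition of $K_*(\A_i)\to K_*(\A)$ with $\kappa$. The algebras $u_i^{(1)}\D u_i^{(1)*}$ are free in $\D*\Sc_1$. So there is an embedding $\Phi\colon\M\to\N$ with
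$$
\Phi|_{\A_i}=\Ad(u_i^{(1)})\circ\iota_i
$$
that maps each $\Sc_j$ identically onto $\Sc_{j+1}$. By (F2) it induces $\kappa$. Its restriction $\Phi_1\colon\A*\Sc_1\to\D*\Sc_1*\Sc_2$ is an isomorphism on $K_*$, and hence on $\uK T$.

By Theorem 4.1(ii), there is an embedding $\psi\colon\D\to\A*\Sc_1$ that induces $\kappa^{-1}$. Both $\Phi_1\psi$ and the inclusion $\D\to\D*\Sc_1*\Sc_2$ are isomorphisms on $\uK T$. By (F3), after composing $\psi$ with an embedding $\D\to\D$ we may assume that they agree on $\uK T$. Theorem 4.1(i) then gives:

\smallskip
(a) $\Phi_1\psi$ is approximately unitarily equivalent to the inclusion of $\D$ in $\D*\Sc_1*\Sc_2$.
\smallskip

\noindent Moreover $\Phi_1\psi\iota_i$ and $\Phi_1|_{\A_i}$ both agree with $\iota_i$ on $\uK T$. Cancelling $\uK T(\Phi_1)$ and using Theorem 4.1(i) again, we get:

\smallskip
(b) $\psi\iota_i$ is approximately unitarily equivalent to the inclusion of $\A_i$ in $\A*\Sc_1$.
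\smallskip

Let $\Psi\colon\N\to\M$ be the embedding that equals $\psi$ on $\D$ and maps each $\Sc_j$ identically onto $\Sc_{j+1}$. Then
$$
\Psi\Phi|_{\A_i}=\Ad(u_i^{(2)})\circ\psi\iota_i.
$$
By (b) and Lemma 5.2, on any finite set $F\subset\A$ the map $\Psi\Phi$ is approximated by some $\beta\in\Aut_0(\A*\Sc_1*\Sc_2)$. Extend $\beta$ by the identity on the remaining $\Sc_j$. Let $\pi_r$ be the automorphism of $\M$ that permutes $\Sc_1,\ldots,\Sc_{r+2}$ cyclically by $j\mapsto j+2$ and fixes the other factors. Then $\beta\pi_r$ approximates $\Psi\Phi$ on $F$ and agrees with it on $\Sc_1*\cdots*\Sc_r$. Hence $\Psi\Phi\in\overline{\Aut_0(\M)}$.

By (a), the same argument with an inner automorphism $\beta$ of $\D*\Sc_1*\Sc_2$ gives $\Phi\Psi\in\overline{\Aut_0(\N)}$. Lemma 2.1(ii) completes the proof.
\end{proof}

\subsection{Conclusion}

\begin{theorem}
Let $\A$ and $\B$ be finite or countable free products of nuclear tracial algebras satisfying the UCT. Assume that both satisfy Avitzour's condition. Then $\A\cong\B$ if and only if $\Ell(\A)\cong\Ell(\B)$. Every isomorphism of the invariants is induced by an isomorphism of the algebras.
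\end{theorem}

\begin{proof}
The traces are unique by (F1), so an isomorphism of the algebras induces one of the invariants. Conversely, let an isomorphism of the invariants be given. By (F3), choose a model $\D$ and compatible identifications of $\Ell(\D)$ with both. Theorems 3.1 and 5.1 give
$$
\A\cong\A*\Sc\cong\D*\Sc\cong\B*\Sc\cong\B,
$$
and the composition induces the given isomorphism.
\end{proof}

\begin{remark}
Some hypothesis of Avitzour type is needed, since $\mathbb C^2*\mathbb C^2$ is not simple and has the same invariant as $\mathbb C^2*\mathbb C^2*\Sc$. There are also simple free products that fail Avitzour's condition. For these we obtain the classification only after taking the free product with $\Sc$, by Theorem 5.1.
\end{remark}

\section{Free products of groups and of finite dimensional C$^*$-algebras}

\subsection{Amenable groups}

\begin{theorem}
Let $G$ and $H$ be countable groups, each a free product of at least two nontrivial amenable groups, and neither isomorphic to $\Z_2*\Z_2$. Then $C_r^*(G)\cong C_r^*(H)$ if and only if $\Ell(C_r^*(G))\cong\Ell(C_r^*(H))$. In particular,
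$$
C_r^*(\mathbb F_2)\cong C_r^*(BS(1,2)*\Z),\qquad
C_r^*(\Z^3*\mathbb F_2)\cong C_r^*(\Z^2*\Z^2*\Z^2).
$$
\end{theorem}

\begin{proof}
C$^*$-algebras of amenable groups are nuclear and satisfy the UCT \cite{Tu}. Each of $G,H$ is the free product of a group of order at least $2$ and a group of order at least $3$. This gives Avitzour's condition, so Theorem 5.2 applies.

For $BS(1,2)=\Z[\frac12]\rtimes\Z$, the Pimsner--Voiculescu sequence gives $K_0=\Z\cdot[1]$ and $K_1=\Z$, as for the group $\Z$. By (F2), the first two algebras have the same invariant. For each of the last two, (F2) gives $K_0=\Z^4$ and $K_1=\Z^6$. The trace is integer valued on $K_0$, so $K_0=\Z\cdot[1]\oplus\ker\tau_*$, and the invariants again agree.
\end{proof}

\subsection{Finite groups and matrix algebras}

\begin{theorem}
Let $G=G_1*\cdots*G_r$, where $r\ge2$, the $G_i$ are nontrivial finite groups, and $G\not\cong\Z_2*\Z_2$. Let $k_i$ be the number of conjugacy classes of $G_i$. Among such groups, a complete isomorphism invariant of $C_r^*(G)$ is the pair
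$$
k=\sum_{i=1}^r(k_i-1),\qquad N=\operatorname{lcm}(|G_1|,\ldots,|G_r|).
$$
\end{theorem}

\begin{proof}
By (F2), $K_1=0$, $K_0\cong\Z^{k+1}$ and $\tau_*K_0=\frac1N\Z$. So $k$ and $N$ are invariants.

Conversely, choose $e\in K_0$ of trace $1/N$. Then $K_0=\Z e\oplus\ker\tau_*$, and $[1]=Ne+v$ with $v\in\ker\tau_*\cong\Z^k$. The trivial representations of the $G_i$ define a homomorphism $K_0\to\Z$ that sends $[1]$ to $1$. Hence no prime divides both $N$ and $v$, so $v$ has order $N$ in $(\Z/N)^k$. Since $k\ge2$, the group $SL_k(\Z)$ is transitive on the elements of order $N$. Changing $e$ changes $v$ by an arbitrary element of $N\Z^k$. So we may assume that $v$ is the first basis vector. Thus $\Ell(C_r^*(G))$ depends only on $k$ and $N$, and Theorem 6.1 applies.
\end{proof}

\begin{example}
(1) Both $\Z_2*\Z_3=PSL_2(\Z)$ and $\Z_2*S_3$ have $(k,N)=(3,6)$. So their reduced C$^*$-algebras are isomorphic.

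(2) For coprime $p,q\ge2$, the algebra $M_p(\mathbb C)*M_q(\mathbb C)$ satisfies Avitzour's condition and has $(K_0,[1],K_1)=(\Z,pq,0)$. Therefore
$$
M_2(\mathbb C)*M_{15}(\mathbb C)\cong M_3(\mathbb C)*M_{10}(\mathbb C)\cong M_5(\mathbb C)*M_6(\mathbb C).
$$
\end{example}

\subsection{Topological free entropy dimension}

A norm microstate for a self-adjoint tuple $x$ is a tuple of self-adjoint $k\times k$ matrices on which finitely many given polynomials have nearly the same norms as on $x$. Let $\nu_k(\rho)$ be the number of operator norm balls of radius $\rho$ needed to cover these microstates. Then \cite{Voi,HS}
$$
\delta_{top}(x)=\limsup_{\rho\to0}\ \inf\ \limsup_{k\to\infty}\frac{\log\nu_k(\rho)}{k^2|\log\rho|},
$$
where the infimum is over the polynomials and the tolerance. The algebras in Theorem 6.2 have norm microstates by \cite{CM}, so the last theorem applies to them.

\begin{theorem}
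Let $\A$ be a finitely generated free product that satisfies Avitzour's condition and has norm microstates. Then $\delta_{top}$ is unbounded on the finite self-adjoint generating families of $\A$.
\end{theorem}

\begin{proof}
Let $x$ generate $\A$, and let $s=(s_1,\ldots,s_n)$ be a free semicircular family. Since $\Sc\cong\Sc*C^*(s)$, Theorem 3.1 gives $\A\cong\A*C^*(s)$. So it suffices to show that $\delta_{top}(x,s)\ge n$.

Choose microstates $X_k$, along a sequence of sizes $k\to\infty$, on which the norms of all polynomials converge to their norms on $x$. The traces converge too, because $\A$ has a unique trace. Let $G_k$ be an $n$-tuple of independent GUE matrices. By Male's theorem \cite{Male}, the norms of polynomials in $(X_k,G_k)$ converge almost surely to their norms on $(x,s)$. So the projection of each microstate space of $(x,s)$ onto the last $n$ coordinates has Gaussian measure tending to $1$ along this sequence. A ball of radius $\rho$ has Gaussian measure at most $(C\rho)^{nk^2}$, with $C$ absolute. Hence $\nu_k(\rho)\ge\frac12(C\rho)^{-nk^2}$ for large $k$ in the sequence, and $\delta_{top}(x,s)\ge n$.
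\end{proof}

\end{document}
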